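# Stable conical neckpinches for curvature flows of degree greater than one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mean convex necks pinch along cylinders under mean curvature flow. We show that this fails, in a stable way, for the $r$-mean curvature flow with $2\le r\le n-1$, for the flow by $H^\alpha$ with $\alpha>1$, and for a general class of speeds of degree greater than one. Each of these flows has a complete embedded mean convex shrinker asymptotic to a double cone. This shrinker is the singularity model for a nonempty open set of closed initial hypersurfaces, with no symmetry assumed. We also prove that a shrinking end is determined by its asymptotic cone, for every regular admissible cone. This answers a question of Alencar, Batista and Silva Neto.

## 1. Introduction

Let $n\ge2$. We study hypersurfaces of $\mathbb R^{n+1}=\mathbb R\times\mathbb R^n$ moving by
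$$\langle\partial_tX,\nu\rangle=-F(\kappa),\tag{1.1}$$
where $\nu$ is the outer normal and $\kappa$ is the vector of principal curvatures. Except in Theorem C we assume:

**(H)** $F=f^\alpha$ with $\alpha>1$. The function $f$ is defined on an open convex symmetric cone $\Gamma\subset\mathbb R^n$ containing the positive cone and $(0,1,\dots,1)$. It is smooth, positive, symmetric, concave and homogeneous of degree one, has $\partial_if>0$, and extends continuously by zero to $\partial\Gamma$.

This covers $F=S_r^\beta$ on the Gårding cone $\Gamma_r$, where $S_r$ is the $r$th elementary symmetric function, $1\le r\le n-1$ and $\beta>1/r$. We normalize $F(0,1,\dots,1)=1$.

A hypersurface is *admissible* if $\kappa\in\Gamma$ everywhere. Concavity and symmetry give $f\le C\sum\kappa_i$, so admissible hypersurfaces are mean convex. A *shrinker* is a solution of $F=\langle X,\nu\rangle$. A shrinker $\Sigma$ generates the flow $s(t)\Sigma$, where
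$$s=s(t)=\big((\alpha+1)|t|\big)^{1/(\alpha+1)},\qquad t<0.$$

### Previous results

For mean curvature flow, complete embedded mean convex shrinkers of polynomial volume growth are generalized cylinders (Huisken [H], Colding–Minicozzi [CM]). Blow-ups of mean convex flows are convex (Huisken–Sinestrari [HS], White [Wt]). Convexity estimates are also known for many fully nonlinear speeds of degree one [ALM, BH, Ly]. Conical shrinkers do arise from specially chosen closed flows (Lee–Zhao [LZ], after Stolarski [St] for Ricci flow), but they are unstable [CM]. For the fourth-order surface diffusion flow, Wheeler [Wh] constructed conical pinch-off for a finite-codimension family of symmetric data, and left stability on an open set as a problem.

Much less is known in degree greater than one. Closed strictly convex $S_r$-shrinkers are spheres [GLM], and there are gap theorems characterizing spheres and cylinders [ABeS]. Singular shrinking tori are constructed in [CLW]. Alessandroni and Sinestrari [AS] gave an example of a neckpinch for powers of the scalar curvature.

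Alencar, Batista and Silva Neto [ABS] constructed rotational conical *ends* of $S_r$-shrinkers. They left open how these ends continue, including whether a second end can occur [ABS, Question 9.4]. They also proved uniqueness of ends over admissible cones whose links have constant principal curvatures, and asked about general admissible cones [ABS, Question 9.5]. Such uniqueness is due to Wang [Wa] for mean curvature flow (see also [B]). Guo [G] proved it for speeds of degree one under a smallness hypothesis.

To my knowledge, for no speed satisfying (H) was a complete admissible conical shrinker known, nor the shape of a stable neckpinch.

### New results

**Theorem A.** *Assume (H). There is exactly one even function $u:\mathbb R\to(0,\infty)$ with $u''>0$ such that*
$$\Sigma=\{(x,u(x)\omega):x\in\mathbb R,\ \omega\in\mathbb S^{n-1}\}$$
*is an admissible shrinker. It is smoothly asymptotic to a double cone $\{|y|=\sigma|x|\}$ with $0<\sigma<\infty$.*

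*The linearization of the rescaled flow at $\Sigma$ has discrete spectrum in its natural weighted $L^2$ space. Its nonnegative eigenvalues are $\alpha+1$, $1$ and $0$, with multiplicities $1$, $n+1$ and $n$. The corresponding eigenfunctions are generated by dilations, translations and rotations.*

We call $\Sigma$ the *hourglass* and write $U(x,t)=s\,u(x/s)$. For mean curvature flow no such hypersurface exists [KM].

**Definition.** A smooth bounded family $M_t$, $t_*\le t<0$, of closed embedded admissible hypersurfaces has *hourglass shape* if the following hold for some $\epsilon,\delta>0$.

* (a) In a fixed neighbourhood of the origin, $M_t=\{(x,(U+\hat w)\omega):|x|<\delta\}$, where $\hat w=\hat w(x,\omega,t)$ satisfies, for all $i,j,l$,
$$|\partial_x^i\nabla_\omega^j\partial_t^l\hat w|\le C_{ijl}\,(|x|+s)^{1+\epsilon-i-(\alpha+1)l}.$$
* (b) Away from the origin, the family extends smoothly to $t=0$ as a family of embedded admissible hypersurfaces.

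A flow *ends in an hourglass neckpinch* if, after a rigid motion and a time translation, it has hourglass shape on a final time interval.

Such a flow becomes singular at exactly one point. Its curvature blows up at the type I rate $s^{-1}$, and $s^{-1}M_t\to\Sigma$ locally smoothly. The final hypersurface has the double cone as its tangent cone.

**Theorem B.** *Assume (H). Among smooth closed embedded admissible hypersurfaces, those whose flow ends in an hourglass neckpinch form a nonempty set that is open in the $C^3$ topology. This set contains embedded $n$-spheres.*

The ratio $\kappa_{\min}/\kappa_{\max}$ is negative at the waist of $\Sigma$. So for every speed in (H), the Huisken–Colding–Minicozzi classification fails, and the convexity estimate fails on an open set of initial data. We do not claim that every neckpinch is of this type.

**Theorem C.** *Let $F$ be any smooth symmetric function on an open symmetric cone $\Gamma$, homogeneous of degree $\alpha>0$, with $\partial_iF>0$. Let $\mathcal C$ be an oriented admissible cone over a smooth closed hypersurface of $\mathbb S^n$. Suppose that two shrinking ends, oriented compatibly with $\mathcal C$, are normal graphs over the end of $\mathcal C$ of functions $w_1,w_2$ with $|\nabla^jw_i|=o(|X|^{1-j})$ for all $j\ge0$. Then the two ends coincide outside a compact set.*

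This answers [ABS, Question 9.5]. For smooth speeds and smoothly asymptotic ends it also removes Guo's smallness hypothesis.

The main new step is a change of variables (Section 3) that turns the profile equation into a cooperative system. It yields uniqueness and strict linear stability in all dimensions without numerical input. The other techniques have precedents. Shooting from a constant solution is classical for blow-up profiles [SGKM]. Weighted $L^2$ estimates are combined with outer barriers in [V, St]. Unstable modes are removed by adjusting symmetry parameters in [D].

We use standard parabolic theory [Li] and Sturm–Liouville theory [We]. We write $\langle x\rangle=(1+x^2)^{1/2}$, and $c,C$ denote positive constants.

## 2. Existence of the hourglass

Put $G(q)=F(-q,1,\dots,1)$. By (H), $G$ is defined on an interval $(-\infty,q_*)$ with $0<q_*\le n-1$. It satisfies $G(0)=1$, $G'<0$ and $G(q_*-)=0$, and $\log G$ is concave. Hence
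$$g=-G'/G>0,\qquad \gamma=qg,\qquad \gamma'>0\ \text{ on }[0,q_*).$$

For a profile $u>0$ set
$$p=u',\quad W=\sqrt{1+p^2},\quad h=u-xp,\quad q=uu''/W^2 .$$
Then $\kappa=(uW)^{-1}(-q,1,\dots,1)$ and $\langle X,\nu\rangle=h/W$. The shrinker equation is
$$G(q)=P,\qquad P:=u^\alpha W^{\alpha-1}h.\tag{2.1}$$
This is a smooth second-order ODE on the region $u>0$, $0<P<G(-1)$.

Let $u_a$ be the solution with $u(0)=a$ and $u'(0)=0$. It is even, and $u_1\equiv1$. For $a\in(0,1)$ let $[0,x_a)$ be the maximal interval on which $0<P<1$, that is, $0<q<q_*$. On $(0,x_a)$ we have $u''>0$ and $h>0$. So $0<p<u/x$, and both $h$ and $u/x$ decrease.

On this interval define
$$Y=\frac{p^2}{W^2},\quad v=\frac{xp}{h},\quad \ell=\log(1+v)=\log\frac uh,\quad k=\frac{vq}{Y}=\frac{xuu''}{ph}.$$
A dot denotes $d/d\log u=(u/p)\,d/dx$. Direct differentiation gives $(\log W)^{\cdot}=q$ and $(\log h)^{\cdot}=-k$. Hence
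$$\dot Y=2q(1-Y),\qquad \dot\ell=1+k,\qquad -g\dot q=(\log P)^{\cdot}=\alpha+(\alpha-1)q-k.\tag{2.2}$$

**Lemma 2.1.** *There is $a\in(0,1)$ with $x_a=\infty$.*

*Proof.* If $x_a<\infty$, then $u$ and $p$ have finite limits at $x_a$. So either $P\to1$ (type I) or $P\to0$ (type II). Since $(0,1)$ is connected, it suffices to show that each type occurs on a nonempty open set.

*Type I is open.* At $x_a$ we have $q=k=0$. By (2.2), $P$ crosses the value $1$ transversally.

*Type II is open.* Let $a$ be of type II, so that $h\to0$ at $x_a$. For $a'$ near $a$, monotonicity of $u/x$ bounds $u$ and $W$ uniformly on $[0,\min(x_{a'},x_a+1))$. Hence there are $h_0,c>0$ such that, on this interval, $x\ge x_a/2$ and $h<h_0$ imply
$$q>q_*/2,\qquad h'=-xqW^2/u\le-c.$$
Choose $x_1\in(x_a/2,x_a)$ with $h(x_1)<\min(h_0,c)$. This inequality persists for $a'$ near $a$. It forces $x_{a'}<x_1+1$, with type II.

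*Values near $1$ are of type I.* The function $J=\partial_au_a|_{a=1}$ solves $-g(0)J''=(\alpha+1)J-xJ'$. So $y=-\partial_aq|_{a=1}=-J''$ satisfies
$$g(0)y''=xy'-(\alpha-1)y,\qquad y(0)>0,\quad y'(0)=0.$$
Since $\alpha>1$, we have $y'<0$ and $y''<0$ for $x>0$ as long as $y>0$. Thus $y(x_1)<0$ for some $x_1$. For $a<1$ close to $1$, $P$ stays close to $1$ on $[0,x_1]$ and $q(x_1)<0$.

*Values near $0$ are of type II.* We have $(\arctan p)'=q/u\le q_*/a$. So $p\le1$ for $x\le\pi a/(4q_*)$, and afterwards $p<u/x\le C$, with $C$ independent of $a$. Thus $u\le a+Cx$ and $h\le a$ on $[0,x_a)$. Fix $R$ with
$$\int_0^R\frac{q_*\,dx}{2(1+Cx)}>\frac\pi2.$$
For $x\le Ra$ we have $P\le C_Ra^{\alpha+1}$, hence $q>q_*/2$ if $a$ is small. Since $\arctan p<\pi/2$, it follows that $x_a\le Ra$, with type II. ∎

We call a solution with $x_a=\infty$ *global*. Global solutions are exactly the even admissible profiles with $u''>0$. For such a solution $p$ increases, $u/x$ decreases and $p<u/x$. So both tend to a common limit $\sigma\in(0,\infty)$.

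## 3. A cooperative system

The key variable is
$$m=\frac{k+q}{1+q},\qquad\text{so that}\quad k=m+q(m-1).$$
Geometrically, $m=d\log F/d\log\kappa_{\max}$ along the profile. The functions $q,k,m,\ell$ are smooth and even in $x$. At $x=0$ we have $k=m=1$, and $\ell=q(0)a^{-2}x^2+O(x^4)$.

From $k=vq/Y$ and (2.2),
$$\frac{\dot k}{k}=\frac{1-k}{v}+1+k+2q+\frac{\dot q}{q}.$$
Now use $k-1=(1+q)(m-1)$, $1+k+2q=(1+q)(m+1)$ and $(1+q)\dot m=\dot k+(1-m)\dot q$. We obtain
$$-g\dot q=(\log P)^{\cdot}=(1+q)(\alpha-m),\tag{3.1}$$
$$\dot m=kB-\frac{m(\alpha-m)}{\gamma},\qquad B:=m+1-\frac{m-1}{v}.\tag{3.2}$$

We repeatedly use the following fact.

**(∗)** *Suppose $e'=\Theta+\beta e$ on $(z_0,z_1]$, with $\Theta>0$, with $\beta\le0$ near $z_0$, and with $e(z_0+)=0$. Then $e>0$.*

Indeed, if $e\le0$ at some point, then $e<0$ at all earlier points. So $e'>0$ near $z_0$, contradicting $e(z_0+)=0$.

**Lemma 3.1.** *On a global solution, for $x>0$, we have $1<m<\alpha$, $B>0$ and $\dot q<0$. Moreover*
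$$h\asymp\langle x\rangle^{-\alpha},\qquad e^\ell\asymp\langle x\rangle^{\alpha+1},\qquad q\le Ce^{-\ell},\qquad \alpha-m\le C\gamma .$$

*Proof.* The function $e=m-\alpha$ is initially negative. By (3.2) it solves a linear equation with source term $k[\alpha+1-(\alpha-1)/v]$. At a first zero of $e$ this source is nonnegative, and it remains so because $v$ increases. Then $m\ge\alpha$ from there on, and $q$ is nondecreasing. This is impossible, since $(\log W)^{\cdot}=q$, $W$ is bounded and $\log u\to\infty$. Hence $m<\alpha$ and $\dot q<0$.

Next, $e=m-1$ solves $\dot e=\Theta+\beta e$. Here $\Theta=2-(\alpha-1)/\gamma$ is decreasing, and $\beta=-k/v+O(1)$ near $x=0$. If $e\le0$ at some point, then $\Theta\le0$ there by (∗). So $e\le0$ from there on. Then (3.1) gives $P\to\infty$, contradicting $P<1$. Hence $m>1$.

The function $e=v-(m-1)/(m+1)$ has the sign of $B$, and
$$\dot e=\dot v+\frac{2m(\alpha-m)}{\gamma(m+1)^2}-\frac{2k}{(m+1)v}\,e.$$
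So $B>0$ by (∗).

We now know that $k$ is bounded and $0<kB\le C_0$. If $\alpha-m>C_0\gamma$ at some point, then $\dot m<0$ there. The inequality persists because $\gamma$ decreases, and again $P\to\infty$. Thus $\alpha-m\le C_0\gamma$. The remaining claims follow from $u\asymp\langle x\rangle$, (2.1) and $q=kY/v$. ∎

**Regularity at the final time.** The function $U$ solves
$$U_t=-U^{-\alpha}(1+U_x^2)^{(1-\alpha)/2}\,G\!\left(\frac{UU_{xx}}{1+U_x^2}\right).\tag{3.3}$$
We have $0<q\le q(0)<q_*$, and $\dot q$ is bounded. So on $[1,4]\times[-1,0)$ the equation is uniformly parabolic, and $U^{\pm1},U_x,U_{xx},U_{xxx}$ are bounded. Then $U_t$ and $U_{xt}$ are bounded, and by interpolation $U_{xx}$ is uniformly Hölder continuous. Interior Schauder estimates now bound all derivatives up to $t=0$.

By scaling, $U$ extends smoothly to $\{t\le0\}\setminus\{(0,0)\}$, with
$$U(x,0)=\sigma|x|,\qquad U\asymp|x|+s,\qquad|\partial_x^i\partial_t^lU|\le C_{il}(|x|+s)^{1-i-(\alpha+1)l}.\tag{3.4}$$
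In particular $\Sigma$ is smoothly asymptotic to the double cone.

**Proposition 3.2.** *The global solution $u=u_a$ is unique. Let $J=\partial_au_a$. Then $J/h$ is strictly decreasing on $(0,\infty)$, and $|J|+|J'|$ is not polynomially bounded.*

*Proof.* With $\ell\in[0,\infty)$ as independent variable, (3.1) and (3.2) become
$$q_\ell=\Phi_1:=-\frac{(1+q)(\alpha-m)}{g(1+k)},\qquad m_\ell=\Phi_2:=\frac{kB}{1+k}-\frac{m(\alpha-m)}{\gamma(1+k)}.$$
For fixed $\ell$, consider the convex set $\{0<q<q_*,\ 1<m<\alpha,\ B>0\}$. On it $k$ increases in both $q$ and $m$, $\gamma'>0$, and $B$ is independent of $q$. Therefore
$$\partial_m\Phi_1>0,\qquad\partial_q\Phi_2>0.$$
Also
$$\partial_m\Phi_2=\frac{(1+q)B}{(1+k)^2}+\frac{k(1-1/v)}{1+k}+\frac{2m-\alpha}{\gamma(1+k)}+\frac{(1+q)m(\alpha-m)}{\gamma(1+k)^2}.$$
Along a global solution, or on the segment joining two of them, this is negative for small $\ell$. By Lemma 3.1 it is at least $ce^\ell$ for large $\ell$.

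Let $(\delta q,\delta m)$ denote either of the following:

* the difference $(q_1-q_2,m_1-m_2)$, at equal $\ell$, of two global solutions with $a_1<a_2$;
* the derivative $-\partial_a(q,m)$, at fixed $\ell$, along a global solution.

In both cases $\delta q(0)>0$, because $G(q(0))=a^{\alpha+1}$, and $\delta m(0)=0$. The pair solves a linear system whose coefficients have the signs just found. By (∗), $\delta m>0$ as long as $\delta q>0$. The first equation keeps $\delta q>0$ as long as $\delta m\ge0$. So both are positive for all $\ell>0$, and
$$\delta m\ge c\exp(ce^\ell)\quad\text{for large }\ell.\tag{3.5}$$
In the first case this contradicts $1<m_i<\alpha$. This proves uniqueness.

Consider the second case. By (2.1), $m$ and $\ell$ are smooth functions of $(x,u,p)$. By Lemma 3.1 their first derivatives along the profile are polynomially bounded for $x\ge1$, and $m_\ell$ is bounded. Thus $|\delta m|\le Cx^C(|J|+|J'|)$, and (3.5) shows that $|J|+|J'|$ is not polynomially bounded.

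Finally, by (2.2),
$$Y_\ell=\frac{2qY(1-Y)}{Y+vq},$$
and the right side increases in $q$. Near $\ell=0$, the identity $Y=vq/k$ gives $\delta Y=v(\delta q(0)+o(1))>0$. Hence $\delta Y>0$, and so $\delta p>0$, for all $\ell>0$.

At fixed $x$ we have $\ell_a=x(uJ'-pJ)/(uh)$, while $\ell_x=p(1+k)/u$. Therefore
$$-\delta p=J'-u''\frac{\ell_a}{\ell_x}=\frac{h}{1+k}\Big(\frac Jh\Big)'.$$
So $J/h$ is strictly decreasing. ∎

## 4. The spectrum

Consider graphs of radius $U+s\,w(x/s,\omega,\tau)$, where $\tau=-\log s$. The linearization of (1.1) is $w_\tau=\mathcal Lw$, with
$$\mathcal Lw=\mathsf a\,w_{xx}+(\mathsf b-x)w_x+\mathsf c\Big(w+\frac{\Delta_\omega w}{n-1}\Big)+w,$$
$$\mathsf a=\frac{hgu}{W^2},\qquad\mathsf b=\frac{hp}{W^2}(\alpha-1-2\gamma),\qquad\mathsf c=\frac{h(\alpha+\gamma)}{u}.$$
The terms without $\Delta_\omega$ come from differentiating (3.3). By $O(n)$-invariance, the only other term is a multiple of $\Delta_\omega$. Its coefficient is fixed by translation invariance, which gives $\mathcal L\omega_i=\omega_i$.

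By Lemma 3.1, $\mathsf a\asymp\langle x\rangle^{1-\alpha}$, $\mathsf b=O(\langle x\rangle^{-\alpha})$ and $\mathsf c\asymp\langle x\rangle^{-\alpha-1}$. The operator is symmetric for the measure
$$d\mu=\mathsf a^{-1}e^{-\Psi}dx\,d\omega,\qquad\Psi'=(x-\mathsf b)/\mathsf a,$$
and $\Psi\asymp|x|^{\alpha+1}$ at infinity. We take the Friedrichs extension, with quadratic form $Q(w)=\langle\mathcal Lw,w\rangle_\mu$. Smooth functions with polynomially bounded derivatives lie in its domain.

Integrating $\partial_x\big(x\langle x\rangle^{\alpha-1}w^2e^{-\Psi}\big)$ and using Cauchy–Schwarz gives
$$\int\langle x\rangle^{\alpha+1}w^2\,d\mu\le C\int(\mathsf a\,w_x^2+w^2)\,d\mu.\tag{4.1}$$
With Rellich's theorem, this shows that the resolvent is compact.

Let $\mathcal L_l$ be the operator induced on spherical harmonics of degree $l$. By Sturm's theorem [We, Chapter 14], its eigenvalues $\lambda_0>\lambda_1>\cdots$ are simple, and the $j$th eigenfunction has exactly $j$ zeros. By reflection symmetry that eigenfunction has parity $(-1)^j$.

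The symmetries of (1.1) give the following eigenfunctions, as one can also check directly.

| symmetry | eigenfunction | eigenvalue |
|---|---|---|
| dilation | $h$ | $\alpha+1$ |
| translations | $p$ and $\omega_i$ | $1$ |
| rotations | $(x+up)\,\omega_i$ | $0$ |

We show that all other eigenvalues are negative.

*Degree $l\ge2$.* Substitution gives
$$\mathcal L_lu\le\mathcal L_2u=-h\Big[(\alpha-1)(1-Y)+2\gamma Y+\frac{2(\alpha+\gamma)}{n-1}\Big]<0.$$
Pairing with the positive top eigenfunction of $\mathcal L_l$ shows that $\lambda_0<0$.

*Degree $l=1$.* The function $1$ has no zero and $x+up$ has exactly one. So $\lambda_0=1$, $\lambda_1=0$ and $\lambda_2<0$.

*Degree $l=0$.* The function $h$ has no zero and $p$ has exactly one. So $\lambda_0=\alpha+1$ and $\lambda_1=1$.

The even function $J$ solves $\mathcal L_0J=0$, and by Proposition 3.2 it has at most one positive zero. For $\eta$ compactly supported in $\{J\ne0\}$,
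$$Q(J\eta)=-\int\mathsf a\,J^2(\eta')^2\,d\mu\le0.$$
By density, $Q\le0$ on the even functions that vanish at the zeros of $J$. These have codimension at most one among even functions, so $\lambda_2\le0$.

Suppose $\lambda_2=0$. Its eigenfunction is even, hence a multiple of $J$. Take $R$ so large that $\mathcal L_0x^2<0$ on $[R,\infty)$ and, by (4.1), $Q$ is negative definite on functions supported there. Take $C$ with $CR^2>|J(R)|$. Then $\phi=(\pm J-Cx^2)_+\mathbf 1_{x\ge R}$ lies in the form domain and has $Q(\phi)\ge0$. Hence $\phi=0$, and $|J|\le Cx^2$ for $x\ge R$.

By the mean value theorem, $e^{-\Psi}J'\to0$ along a sequence tending to infinity. Integrating the equation gives
$$J'(x)=\int_x^\infty e^{\Psi(x)-\Psi(y)}\,\frac{(1+\mathsf c)J}{\mathsf a}(y)\,dy.$$
So $J'$ is also polynomially bounded, contradicting Proposition 3.2. Thus $\lambda_2<0$, and **Theorem A is proved.** ∎

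Let $\mathcal E$ be the $(2n+2)$-dimensional span of the eigenfunctions in the table, and let $\Pi$ be the orthogonal projection onto it. Fix $\epsilon_0>0$ with $\mathcal L\le-\epsilon_0$ on $\mathcal E^\perp$.

## 5. Proof of Theorem B

### 5.1 Reduction to a perturbation statement

Let $\hat M_t$ have hourglass shape. We may assume $\epsilon<\min(\epsilon_0,1/2)$ and, after a parabolic dilation, $\delta>3$.

For $t$ near $0$, parametrize $\hat M_t$ by embeddings $\hat X$ of a closed manifold $N$ containing the *neck* $(-3,3)\times\mathbb S^{n-1}$. We arrange that $\hat X=(x,(U+\hat w)\omega)$ on the neck, and that $\hat X$ is smooth up to $t=0$ away from the waist $\{0\}\times\mathbb S^{n-1}$. Choose a smooth time-independent $V:N\to\mathbb R^{n+1}$ with $V=(0,\omega)$ on the neck and $\langle V,\nu\rangle\ge c$ for $t$ near $0$.

The family $\hat X+wV$ solves (1.1) exactly when
$$w_t=-\frac{F+\langle\hat X_t,\nu\rangle}{\langle V,\nu\rangle}=:E+Lw+\mathcal N(w).\tag{5.1}$$
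Here $F$ and $\nu$ are evaluated on $\hat X+wV$. The term $E$ is the value at $w=0$, $L$ is the linearization, and $\mathcal N$ is the remainder.

Call $\hat M_t$ an *approximate solution* if $E$ vanishes identically on a fixed neighbourhood of the waist and vanishes at $t=0$.

**Proposition 5.1.** *Let $\hat M_t$ be an approximate solution, and let $t_0<0$ be close enough to $0$. Then every smooth hypersurface sufficiently $C^4$-close to $\hat M_{t_0}$ has a flow that ends in an hourglass neckpinch.*

*Proposition 5.1 implies Theorem B.* For openness, apply the proposition to a given flow ending in an hourglass neckpinch, for which $E=0$. By continuous dependence and parabolic smoothing, flows with $C^3$-close initial data are $C^4$-close at time $t_0$.

For nonemptiness, take a convex body of revolution that agrees with $\{|y|\le\sigma x\}$ for $x\le4$, is smooth away from the origin, and ends in a spherical cap. Let $M_*$ be the union of its boundary and the mirror image in $\{x=0\}$. Away from the origin its principal curvatures are $(\kappa_1,\kappa_2,\dots,\kappa_2)$ with $\kappa_1\ge0$ and $\kappa_2>0$. So it is admissible there.

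Parametrize $M_*$ by $X_*:\mathbb S^n\to\mathbb R^{n+1}$, with $X_*=(x,\sigma|x|\omega)$ on the neck, and choose $V$ as above. Let $\chi(x)$ be a cutoff supported in the neck and equal to $1$ for $|x|\le2$. Put
$$\hat X=X_*+\Big[\chi\,(U-\sigma|x|)-(1-\chi)\,t\,\frac{F}{\langle V,\nu\rangle}\Big|_{M_*}\Big]V.$$
For $t<0$ near $0$ these are smooth embedded spheres, equal to $s\Sigma$ for $|x|\le2$. By (3.3) and (3.4), they have hourglass shape and $E=0$ at $t=0$. So they form an approximate solution. ∎

### 5.2 Weighted norms

In the rest of this section, constants are independent of $t_0$ unless stated otherwise. Write $s_0=s(t_0)$ and $\tau_0=-\log s_0$.

Let $d=|x|$ on the neck, extended smoothly and positively to the rest of $N$, and put $\rho=d+s$. To each point of $N\times[t_0,0)$ attach a backward parabolic cylinder of radius $c\rho$ and duration $c\rho^{\alpha+1}$, truncated at time $t_0$. Rescale space by $\rho^{-1}$ and time by $\rho^{-\alpha-1}$. On the neck this means using the coordinates $(x/\rho,\omega,t/\rho^{\alpha+1})$.

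By (3.4), (a) and (b), the maps $\hat X/\rho$ and $V$ have uniformly bounded derivatives of all orders on the rescaled cylinders. Moreover $\rho\kappa$ stays in a compact subset of $\Gamma$. So the rescaled equations (5.1) are uniformly parabolic and uniformly smooth near $w=0$.

Let $|\cdot|_j$ be the parabolic Hölder norm of order $j+\frac12$ on a rescaled cylinder. Taking suprema over all cylinders, define
$$\|w\|_{\mathcal X}=\sup\rho^{-1-\epsilon}|w|_2,\qquad\|\varphi\|_{\mathcal Y}=\sup\rho^{\alpha-\epsilon}|\varphi|_0.$$
Let $\mathcal X_0$ be the analogue of $\mathcal X$ for functions at time $t_0$. The local Schauder estimates give
$$\|w\|_{\mathcal X}\le C\big(\sup\rho^{-1-\epsilon}|w|+\|w_t-Lw\|_{\mathcal Y}+\|w(t_0)\|_{\mathcal X_0}\big),\tag{5.2}$$
and the same holds on each interval $[t_0,t_1]$.

Since $\rho$ is bounded, for $w,w'$ small in $\mathcal X$ we have
$$\|\mathcal N(w)-\mathcal N(w')\|_{\mathcal Y}\le C(\|w\|_{\mathcal X}+\|w'\|_{\mathcal X})\|w-w'\|_{\mathcal X}.\tag{5.3}$$
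The error $E$ is smooth up to $t=0$, vanishes there, and is supported away from the waist. Hence
$$\|E\|_{\mathcal Y}\to0\quad\text{as }t_0\to0.\tag{5.4}$$

### 5.3 Symmetry parameters

For $\theta=(\theta_0,\theta_1,\theta_2)\in\mathbb R\times\mathbb R^{n+1}\times\mathbb R^n$ with $|\theta|\le1$, define the similarity
$$T_\theta X=\exp\big(s_0^\epsilon(\theta_0+\Omega_{\theta_2})\big)X+s_0^{1+\epsilon}\theta_1,\qquad\Omega_e(x,y)=(-e\cdot y,\,xe).$$
For small $s_0$, the hypersurface $T_\theta\hat M_{t_0}$ is a graph $\hat X+I(\theta)V$, with $I(0)=0$.

At scale $\rho\ge s_0$, the map $T_\theta$ is a similarity with parameters $s_0^\epsilon(\theta_0,s_0\theta_1/\rho,\theta_2)$. Hence
$$\|D^jI\|_{\mathcal X_0}\le Cs_0^{j\epsilon}\sup\rho^{-\epsilon}\le Cs_0^{(j-1)\epsilon},\qquad j=1,2.\tag{5.5}$$

Put $K=DI(0)$. Let $\zeta(x)$ be a cutoff supported in the neck and equal to $1$ for $|x|\le1$. With $\xi=x/s_0$, condition (a) gives
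$$s_0^{-1-\epsilon}\zeta\,K\theta=\phi_\theta(\xi,\omega)+O\big(s_0^\epsilon\langle\xi\rangle^{1+\epsilon}|\theta|\big),\tag{5.6}$$
where
$$\phi_\theta=\theta_0h+\theta_1\cdot(-p,\omega)+(\xi+up)\,\theta_2\cdot\omega.$$
The map $\theta\mapsto\phi_\theta$ is an isomorphism onto $\mathcal E$.

### 5.4 The linear problem

**Lemma 5.2.** *For $t_0$ close to $0$, the map*
$$\mathcal T:\mathcal X\times\mathbb R^{2n+2}\to\mathcal Y\times\mathcal X_0,\qquad\mathcal T(w,\theta)=(w_t-Lw,\ w(t_0)-K\theta),$$
*is an isomorphism, and $\|\mathcal T^{-1}\|\le C$.*

*Proof.* Suppose that $w_t-Lw=\varphi$ and $w(t_0)=w_0+K\theta$. Define
$$\tilde w(\xi,\omega,\tau)=s^{-1}(\zeta w)(s\xi,\omega,t).$$
Assume one of the following:

* (i) $w$ is defined on $[t_0,t_1]$ with $t_1<0$, and $\Pi\tilde w(\tau_1)=0$, where $\tau_1=-\log s(t_1)$;
* (ii) $w\in\mathcal X$. Then $\|\tilde w\|_\mu\to0$ as $\tau\to\tau_1:=\infty$.

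Let $Z<\infty$ be the $\mathcal X$-norm of $w$ on its interval of definition, and put
$$D=\|\varphi\|_{\mathcal Y}+\|w_0\|_{\mathcal X_0}+s_0^\epsilon(Z+|\theta|).$$
We show that $Z+|\theta|\le CD$.

*Inner region.* Let $L^0$ be the linearization at $U$. On the neck, (a) gives $|(L-L^0)w|\le C\rho^{2\epsilon-\alpha}Z$. Also $|[L^0,\zeta]w|\le CZ$. Since $2\epsilon<\alpha$ and $\rho\ge s$,
$$|\tilde w_\tau-\mathcal L\tilde w|=s^\alpha\,|(\partial_t-L^0)(\zeta w)|\le CDe^{-\epsilon\tau}.$$
By (5.6),
$$|\tilde w(\tau_0)-s_0^\epsilon\phi_\theta|\le CDs_0^\epsilon\langle\xi\rangle^{1+\epsilon}.$$

On $\mathcal E$ we have $\mathcal L\ge0$. Integrating backward from $\tau_1$ therefore gives $\|\Pi\tilde w(\tau)\|_\mu\le CDe^{-\epsilon\tau}$. At $\tau=\tau_0$ this yields $|\theta|\le CD$.

On $\mathcal E^\perp$ we integrate forward from $\tau_0$ and use $\epsilon<\epsilon_0$. Altogether $\|\tilde w(\tau)\|_\mu\le CDe^{-\epsilon\tau}$. For each fixed $R$ and $s_0\le1/R$, the local $L^2$–$L^\infty$ estimate, applied up to the initial time, now gives
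$$|w|\le C_RDs^{1+\epsilon}\quad\text{on }\{d\le Rs\}.\tag{5.7}$$

*Outer region.* Where $d\ge s$ we have $|L(d^\beta)|\le C_\beta d^{\beta-\alpha-1}$. Put $\overline w=d^{1+\epsilon}+A\,t\,d^{\epsilon-\alpha}$. On $\{d\ge Rs\}$,
$$(\partial_t-L)\overline w\ge(A-C-CAR^{-\alpha-1})\,d^{\epsilon-\alpha}.$$
Fix $A$ and then $R$ so large that, on this set, the right side is at least $d^{\epsilon-\alpha}$ and $\overline w\ge\frac12d^{1+\epsilon}$.

By (5.7) and the initial condition, $|w|\le CD\overline w$ on the parabolic boundary of this set. The maximum principle then gives $|w|\le CD\rho^{1+\epsilon}$ everywhere. By (5.2), $Z\le CD$. For small $s_0$ we absorb the last term of $D$ and obtain
$$Z+|\theta|\le C(\|\varphi\|_{\mathcal Y}+\|w_0\|_{\mathcal X_0}).\tag{5.8}$$

Case (ii) gives injectivity and the bound on the inverse.

For surjectivity, fix $(\varphi,w_0)$ and $t_1<0$, and solve the Cauchy problem on $[t_0,t_1]$ for each $\theta$. The map $\theta\mapsto\Pi\tilde w(\tau_1)\in\mathcal E$ is affine. Its linear part is injective, by (5.8) with zero data. So it has a zero, and the corresponding solution satisfies (5.8). Let $t_1\uparrow0$ and pass to a subsequential limit. ∎

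### 5.5 Proof of Proposition 5.1

Let $M$ be $C^4$-close to $\hat M_{t_0}$, and let $I_M(\theta)$ be the graph function of $T_\theta M$. For fixed $t_0$, we have $I_M\to I$ in $C^1(\{|\theta|\le1\};\mathcal X_0)$ as $M\to\hat M_{t_0}$. Consider the map
$$(w,\theta)\longmapsto\mathcal T^{-1}\big(E+\mathcal N(w),\ I_M(\theta)-K\theta\big).$$
Choose a small radius $\delta_0$, then $t_0$ close to $0$, and then $M$ close to $\hat M_{t_0}$. By Lemma 5.2 and (5.3)–(5.5), this map is a contraction of the closed $\delta_0$-ball of $\mathcal X\times\mathbb R^{2n+2}$.

Its fixed point gives a solution $\hat X+wV$ of (1.1) on $[t_0,0)$ starting from $T_\theta M$. For small $\delta_0$ this solution is admissible. It is embedded, because $(z,\varsigma)\mapsto\hat X(z,t)+\varsigma V(z)$ is injective for $|\varsigma|\le c\rho$.

Schauder bootstrapping on the rescaled cylinders bounds every rescaled derivative of $w$ by $C\rho^{1+\epsilon}$ for $t\ge t_0/2$. Here $C$ may depend on $t_0$ and on the order. These bounds give (a) and (b) for the new flow.

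Finally, (1.1) is invariant under similarities combined with the corresponding rescaling of time. So the flow of $M$ itself ends in an hourglass neckpinch. **Theorem B is proved.** ∎

## 6. Proof of Theorem C

Let $\Lambda$ be the link of $\mathcal C$. Write points of $\mathcal C$ as $e^z\vartheta$ with $\vartheta\in\Lambda$, and put $\beta=\alpha+1$. The symbol $O_\infty$ denotes a bound that holds for all derivatives on the cylinder $\mathbb R\times\Lambda$.

**Step 1: decay.** This step follows [ABS, Lemma 7.1]. For the normal graph of $e^z\phi$ we have $X-X_z=-e^z\phi_z\nu_{\mathcal C}$. So the shrinker equation takes the form
$$e^{\beta z}\phi_z=\mathcal H(\vartheta,\phi,D\phi,D^2\phi),\qquad\mathcal H=-\frac{e^{\alpha z}F}{\langle\nu,\nu_{\mathcal C}\rangle}.$$
The function $\mathcal H$ is smooth near the zero jet, and by homogeneity it does not depend on $z$.

The functions $\phi_i=e^{-z}w_i$ tend to zero with all derivatives. Integrating the equation from infinity gives $\phi_i=O_\infty(e^{-\beta z})$. Their difference $\phi$ solves
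$$e^{\beta z}\phi_z=a^{ij}D_{ij}\phi+a^iD_i\phi+a^0\phi,$$
where each coefficient is independent of $z$ up to an error $O_\infty(e^{-\beta z})$. Each integration of this equation gains a factor $e^{-\beta z}$. So $\phi=O_\infty(e^{-\lambda z})$ for every $\lambda$.

**Step 2: normal form.** The limit of $a^{ij}$ is the derivative of $F$ with respect to the shape operator of $\mathcal C$ at unit radius. It is positive definite. It has no mixed radial–angular entries, because the radial direction is principal.

Divide the equation by $a^{zz}$. Then straighten the vector field $\partial_z+(a^{zi}/a^{zz})\partial_{\vartheta^i}$ by its flow. This removes the mixed second derivatives. The angular part of the field is $O_\infty(e^{-\beta z})$, so the change of coordinates preserves all the bounds above.

With $\nabla$ and $\operatorname{div}$ taken on $\Lambda$, we obtain for large $z$
$$|\mathcal P\phi|\le C(|\phi|+|\phi_z|+|\nabla\phi|),\qquad\mathcal P\phi:=\phi_{zz}+\operatorname{div}(A\nabla\phi)-b\,\phi_z.\tag{6.1}$$
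Here $A$ is symmetric, bounded and uniformly positive, $|A_z|\le Ce^{-\beta z}$, and $b=e^{\beta z}/a^{zz}$ satisfies $b\asymp b_z\asymp e^{\beta z}$.

The angular dependence of $b$ is the obstacle identified in [ABS]. The following Carleman estimate never differentiates $b$ along $\Lambda$.

**Step 3: a Carleman estimate.** For $\lambda\ge1$ and $z\ge0$ put
$$\psi=\lambda(2z+e^{-z}),\qquad\varpi=\lambda+e^{\beta z},\qquad\eta=\frac{\lambda e^{-z}+e^{\beta z}}{\varpi}.$$
Then
$$e^{-z}\le\eta\le1,\qquad|\eta'|\le C\eta,\qquad\varpi^{-1}\le e^{-\beta z}\eta.\tag{6.2}$$
Let $\chi(z)$ vanish for $z\le z_0$ and equal $1$ for $z\ge z_0+1$. Put $y=e^\psi\chi\phi$ and $j=e^\psi\mathcal P(\chi\phi)$. Then
$$j=y_{zz}+\operatorname{div}(A\nabla y)-(2\psi'+b)y_z+\Xi\,y,\qquad\Xi=(\psi')^2-\psi''+b\psi'.$$
With constants independent of $\lambda$ and of large $z_0$,
$$2\psi'+b\asymp\varpi,\qquad|\Xi|\le C\lambda\varpi,\qquad\Xi_z=2\psi'\psi''-\psi'''+b_z\psi'+b\psi''\ge c\lambda\varpi\eta.$$

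By Step 1 there are no boundary terms at infinity in what follows. Multiplying by $-y_z$ and integrating gives
$$\int(2\psi'+b)y_z^2+\frac12\int\Xi_zy^2=-\int jy_z+\frac12\int\langle A_z\nabla y,\nabla y\rangle.$$
Hence
$$\int(\varpi y_z^2+\lambda\varpi\eta y^2)\le C\int\frac{j^2}{\varpi}+Ce^{-\alpha z_0}\int\eta|\nabla y|^2.$$
Multiplying instead by $-\eta y$ gives
$$\int\eta|\nabla y|^2\le C\int\Big(\varpi y_z^2+\lambda\varpi\eta y^2+\frac{j^2}{\varpi}\Big).$$
For large $z_0$ these two inequalities combine to
$$\mathcal I:=\int\big(\varpi y_z^2+\eta|\nabla y|^2+\lambda\varpi\eta y^2\big)\le C\int\frac{j^2}{\varpi}.\tag{6.3}$$

**Step 4: conclusion.** By (6.1),
$$|j|\le C(\lambda|y|+|y_z|+|\nabla y|)+C'e^\psi\mathbf 1_{[z_0,z_0+1]},$$
where $C'$ is independent of $\lambda$. By (6.2), the first term contributes at most $Ce^{-\beta z_0}\mathcal I$ to the right side of (6.3). Fix $z_0$ large enough to absorb it. Since $\lambda\varpi\eta\ge1$, we get
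$$\int_{z\ge z_0+1}e^{2\psi(z)-2\psi(z_0+1)}\phi^2\le C''$$
for all $\lambda\ge1$, with $C''$ independent of $\lambda$. Letting $\lambda\to\infty$ shows that $\phi=0$ for $z>z_0+1$. **Theorem C is proved.** ∎
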